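\documentclass[12pt,reqno]{amsart}
\usepackage[margin=3.1cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Mthm}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{lemA}{Lemma A}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bw}{\bar{w}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\par\nobreak\smallskip}

\begin{document}

\title[Divergent Birkhoff normal forms]
{Explicit polynomial Hamiltonians and an algebraic test for the divergence of Birkhoff normal forms}
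\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Birkhoff normal form at a non-resonant elliptic equilibrium is known to diverge for generic analytic Hamiltonians, but genericity does not decide the question for any given system. In this paper a quartic polynomial perturbation of two harmonic oscillators is written down whose normal form diverges for every non-resonant pair of frequencies and for all non-zero values of its coupling constants.

In each degree $m\geq 5$ a finite algebraic test for divergence is obtained. It applies to a family of codimension $O(m^2)$ among the polynomial Hamiltonians of degree at most $m$, it involves only terms of top degree, and it is passed by a non-empty Zariski open subset of the family.

The proof studies resonances of large prime order $p$. Modulo $p$, the resonant coefficient becomes a residue on a nodal cubic curve, and a Wronskian argument shows that this residue does not vanish.
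\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Take canonical coordinates $(\xi_1,\eta_1,\xi_2,\eta_2)$ on $\R^4$, with actions $I_j=\frac12(\xi_j^2+\eta_j^2)$, and consider the coupled oscillators
\begin{equation}\label{quartic}
H=\omega_1I_1+\omega_2I_2+\lambda\, I_1I_2+\alpha\, I_1\xi_1\xi_2+\beta\,\xi_1^3\,.
\end{equation}
If $\omega_1/\omega_2$ is irrational, a formal symplectic change of variables turns $H$ into a power series in $I_1$ and $I_2$ alone, its Birkhoff normal form. Any number of terms of this series can be computed. This paper is concerned with deciding, for a \emph{given} polynomial Hamiltonian such as \eqref{quartic}, whether the series converges.

\medskip

The normalizing transformation diverges generically, by a theorem of Siegel \cite{Si}, and Moser \cite{Mo} proved its divergence for certain concrete polynomial maps. Divergence of the normal form itself is a stronger property, and the question of whether it occurs was raised by Eliasson (see \cite{PM,Kr}). P\'erez-Marco \cite{PM} showed that, in a finite-dimensional affine family with fixed quadratic part, the normal form either always converges or diverges outside a set of capacity zero. Gong \cite{Go} found analytic examples for certain Liouville frequencies. Krikorian \cite{Kr} proved divergence for a prevalent set of analytic systems with any non-resonant frequency vector, and Fayad \cite{Fa} constructed entire examples for all such vectors.

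Fayad's examples are infinite sums of monomials, adapted to a sequence of rational approximations of the frequency ratio. The genericity theorems leave an exceptional set whose members cannot be identified. They are therefore open to the objection, made by Wintner against Poincar\'e's non-integrability theorem and recalled in \cite{PM}, that a dynamical system has fixed coefficients and not unspecified ones. We know of no specific polynomial Hamiltonian in the literature whose normal form has been proved to diverge. The first result provides one.

\begin{Mthm}{\rm(Theorem \ref{thmA})}
Let $\omega_1/\omega_2$ be irrational, with the oscillators labelled so that $|\omega_1|<|\omega_2|$. For all non-zero real $\lambda,\alpha,\beta$ the Birkhoff normal form of \eqref{quartic} diverges.
\end{Mthm}

\noindent Thus the single choice $\lambda=\alpha=\beta=1$ works for all non-resonant frequencies, Diophantine or not.

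\medskip

In higher degree almost all of the coefficients may be left arbitrary. Put $z=(\xi_1+i\eta_1)/\sqrt2$ and $w=(\xi_2+i\eta_2)/\sqrt2$, and consider
\begin{equation}\label{class}
H=\omega_1I_1+\omega_2I_2+\lambda I_1I_2+P(z,\bar z,w,\bw)\,,\qquad \lambda\in\R\setminus\{0\}\,,
\end{equation}
where $P$ is any real polynomial vanishing to order at least three on the plane $z=0$. If $\deg P\leq m$, collect the terms of $P$ of degree $3$ in $(z,\bar z)$ and degree $m-3$ in $(w,\bw)$, and set $(w,\bw)=(\tau,\tau^{-1})$. The result is a binary cubic form in $(z,\bar z)$. Its discriminant $\Delta(\tau)$ is a Laurent polynomial with exponents between $-4(m-3)$ and $4(m-3)$.

\begin{Mthm}{\rm(Theorem \ref{thmB})}
Let $m\geq5$ and let $\omega_1/\omega_2$ be irrational with $|\omega_1|<(m-3)|\omega_2|$. If $\Delta$ has $8(m-3)$ distinct zeros in $\C^\times$, then the Birkhoff normal form of \eqref{class} diverges.
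\end{Mthm}

\noindent The condition on $\Delta$ defines a non-empty Zariski open set of polynomials $P$, which depends neither on the frequencies nor on $\lambda$. So within the family \eqref{class} divergence holds on an explicit open dense set.

\medskip

The argument runs as follows:
\[
\begin{array}{ccc}
\left\{\begin{array}{c}\text{poles of the normal form}\\ \text{at resonances (\S 2)}\end{array}\right\}
&\longrightarrow&
\left\{\begin{array}{c}\text{a Hamilton--Jacobi}\\ \text{equation (\S 2)}\end{array}\right\}\\[4mm]
&&\Big\downarrow\\[3mm]
\left\{\begin{array}{c}\text{a differential equation}\\ \text{in characteristic $p$ (\S 4)}\end{array}\right\}
&\longleftarrow&
\left\{\begin{array}{c}\text{a nodal cubic}\\ \text{modulo $p$ (\S 3)}\end{array}\right\}
\end{array}
\]
In Section \ref{sec2} the coefficient of each power of $I_1$ in the normal form is shown to be a rational function of $I_2$, so it is enough to find poles close to $I_2=0$. The device of letting an action sweep the frequencies through resonances, and so enter the denominators, is due to Fayad \cite{Fa}. Normal forms with poles along resonances are also studied by Garay and van Straten \cite{GS}.

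For a fixed polynomial the resonant terms cannot be put in by hand. They are generated by the normalization, as long sums with no control over signs, and one has to show that these sums do not cancel. Section \ref{sec3} treats resonances of prime order $p$. The resonant value of $I_2$ is then small as a real number but large $p$-adically, and modulo $p$ only a few terms of $H$ survive. This proves the first theorem. The second needs a study of the surviving terms, which is made in Section \ref{sec4}.

\section{Normal forms along an invariant plane}\label{sec2}

\subsection{Birkhoff normal forms}

We first recall the classical facts \cite{SM}. Suppose that $H=\sum\omega_jI_j+\cdots$, where the omitted terms have degree at least three and the $\omega_j$ are rationally independent. Then some formal symplectic map, tangent to the identity, takes $H$ to a formal power series $N$ in the actions. The series $N$ does not depend on the map chosen.

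\begin{de}
The series $N$ is the \emph{Birkhoff normal form} of $H$. It \emph{diverges} if it converges on no polydisc about the origin.
\end{de}

From now on $H$ has the form \eqref{class}, which includes \eqref{quartic}. Dividing $H$ by $\omega_2$ affects none of our hypotheses or conclusions, so we take $(\omega_1,\omega_2)=(\rho,1)$ with $\rho$ irrational. Write $x=z$ and $y=\bar z$, treat $x,y,w,\bw$ as independent variables, and put $I=xy$ and $s=w\bw$. Then
\begin{equation}\label{H}
H=s+(\rho+\lambda s)I+P(x,y,w,\bw)\,.
\end{equation}
Up to a constant imaginary factor the Poisson bracket is
\[
\{f,g\}=f_xg_y-f_yg_x+f_wg_{\bw}-f_{\bw}g_w\,.
\]
Let $f^*$ be obtained from $f$ by conjugating its coefficients and exchanging $x\leftrightarrow y$, $w\leftrightarrow\bw$. Then $H^*=H$. If $\chi^*=-\chi$, the operator $\ad\chi=\{\chi,\cdot\}$ commutes with $*$.

\subsection{Rationality of the coefficients}

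Let $\cR$ be the ring of quotients $f(w,\bw)/g(s)$, where $f$ and $g$ are polynomials and $g(0)\neq0$. Put $e_l=w^l$ for $l\geq0$ and $e_l=\bw^{-l}$ for $l<0$. An element of $\cR[[x,y]]$ is uniquely a sum of terms
\[
T=f(s)\,x^iy^je_l
\]
with $f$ rational and regular at $0$. Such a term has \emph{order} $i+j$ and \emph{type} $(k,l)=(i-j,l)$. Terms of order at least $n$ will be denoted by $O_n$. The bracket of terms of orders $n$ and $n'$ is $O_{n+n'-2}$, and for any series $M(I,s)$,
\begin{equation}\label{homological}
\{T,M\}=(k\,\partial_IM+l\,\partial_sM)\,T\,.
\end{equation}
The relevant divisors are therefore
\[
D_{k,l}(s)=k(\rho+\lambda s)+l\,.
\]
As $\rho$ is irrational, $D_{k,l}$ is invertible in $\cR$ unless $(k,l)=(0,0)$.

\begin{lem}\label{rational}
The Birkhoff normal form of \eqref{H} is $N=\sum_{j\geq0}N_j(s)I^j$, where each $N_j$ is the Taylor series of a rational function. If these functions have poles arbitrarily close to $0$, then $N$ diverges.
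\end{lem}

\begin{proof}
Consider a real series in $\cR[[x,y]]$ which agrees with \eqref{H} modulo $O_3$. Let $T$ be one of its terms, of order $n\geq3$ and type $(k,l)\neq(0,0)$, and put $\chi=(T-T^*)/D_{k,l}$. By \eqref{homological}, the automorphism $\exp(-\ad\chi)$ removes $T+T^*$ and makes no other change modulo $O_{n+1}$. Each order contains finitely many terms, so all terms of non-zero type can be removed in turn.

Taylor expansion embeds $\cR[[x,y]]$ in $\C[[x,y,w,\bw]]$. There the composite of these automorphisms is a real formal symplectic map tangent to the identity, so the result is the Birkhoff normal form. If it converges for $|I|,|s|<\varepsilon$, then every $N_j$ converges for $|s|<\varepsilon$ and so has no pole in that disc.
\end{proof}

\subsection{Poles and the Hamilton--Jacobi equation}

Fix coprime integers $a\geq3$ and $b$, and put
\begin{equation}\label{resonance}
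\nu=-\frac ba\,,\qquad s_*=\frac{\nu-\rho}{\lambda}\,.
\end{equation}
The number $s_*$ is real and non-zero, and $D_{k,l}(s_*)=0$ if and only if $(k,l)\in\Z(a,b)$.

Choose $\sigma\in\C$ with $\sigma^2=s_*$. Near $s=s_*$ write $w=\sqrt s\,\tau$ and $\bw=\sqrt s\,\tau^{-1}$, using the branch with $\sqrt{s_*}=\sigma$. With $\theta=\tau\,\partial/\partial\tau$ the bracket becomes
\[
\{f,g\}=f_xg_y-f_yg_x+(\theta f)\,g_s-f_s\,(\theta g)\,,
\]
which corresponds to the symplectic form $dx\wedge dy+\tau^{-1}d\tau\wedge ds$.

\begin{prop}\label{HJprop}
If $N_{a-1}$ is regular at $s_*$, then there is a series $S\in x^3\,\C[\tau^{\pm1}][[x]]$ such that
\begin{equation}\label{HJ}
\theta S+(\nu+\lambda\,\theta S)\,xS_x+P\big(x,S_x,\sigma\zeta\tau,\sigma\zeta\tau^{-1}\big)\equiv0\pmod{x^{a+1}}\,,
\end{equation}
where $\zeta=(1+\sigma^{-2}\theta S)^{1/2}$.
\end{prop}

\begin{proof}
We isolate the resonant term, show that it vanishes at $s_*$, and then construct $S$.

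\step{The resonant term}

As in Lemma \ref{rational}, remove all terms of order at most $2a-2$ whose type is not in $\Z(a,b)$. None of the divisors used vanishes at $s_*$, so the resulting automorphism $\Phi$ has coefficients regular at $s_*$. A term of type $n(a,b)$ has order at least $|n|a$. Hence
\begin{equation}\label{K}
\Phi(H)=M(I,s)+T+T^*+O_{2a-1}\,.
\end{equation}
Here $M=s+(\rho+\lambda s)I+\cdots$ is real, and $T$ is a sum of terms of type $(a,b)$:
\[
T=\big(R(s)+O(I)\big)\,x^ae_b\,.
\]
All the coefficients in \eqref{K} are regular at $s_*$.

\step{The pole}

The series $\mathcal D=a\,\partial_IM+b\,\partial_sM=D_{a,b}(s)+O(I)$ is invertible in $\cR[[x,y]]$. Put $\chi=(T-T^*)/\mathcal D$, so that $\{\chi,M\}=T+T^*$ by \eqref{homological}. Since $3a-4\geq2a-1$,
\[
\exp(-\ad\chi)\,\Phi(H)=M-\tfrac12\{\chi,T+T^*\}+O_{2a-1}\,.
\]
Only the $(x,y)$-part of the bracket contributes in order $2a-2$, and so the right-hand side is
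\[
M-\frac{a^2s^{|b|}R(s)R^*(s)}{D_{a,b}(s)}\,I^{a-1}+O_{2a-1}\,.
\]
The rest of the normalization changes only the terms $O_{2a-1}$. By uniqueness of the normal form, $N_{a-1}+a^2s^{|b|}RR^*/D_{a,b}$ is regular at $s_*$. Since $s_*$ is real, $R(s_*)R^*(s_*)=|R(s_*)|^2$. The hypothesis therefore gives $R(s_*)=0$.

\step{The Lagrangian graph}

On the Lagrangian surface $\{y=0,\ s=s_*\}$, equation \eqref{K} now reads $\Phi(H)\equiv s_*$ modulo $x^{a+1}$. The automorphism $\Phi$ is composition with a formal symplectic map
\[
(x,y,\tau,s)\longmapsto(x+O_2,\ y+O_2,\ \tau+O_3,\ s+O_3)\,,
\]
whose coefficients are Laurent polynomials in $\tau$ and holomorphic in $s$ near $s_*$. Restricted to the surface, the first and third components define an automorphism of $\C[\tau^{\pm1}][[x]]$ which preserves the ideal $(x)$. So the image of the surface is a formal graph
\[
y=A(x,\tau)\,,\qquad s=s_*+B(x,\tau)\,,
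\]
with $A,B\in\C[\tau^{\pm1}][[x]]$ divisible by $x^2$ and $x^3$ respectively. On this graph $H\equiv s_*$ modulo $x^{a+1}$.

The graph is Lagrangian, which means that $\theta A=B_x$. Thus $S=\int_0^xA\,dx$ satisfies $S_x=A$ and $\theta S=B$. Substituting in \eqref{H} gives \eqref{HJ}.
\end{proof}

\section{Reduction modulo a prime}\label{sec3}

\subsection{Leading cubics}

Let
\[
C(x,y)=c_3x^3+c_2x^2y+c_1xy^2+c_0y^3
\]
be a binary cubic form. The curve $xy+C(x,y)=0$ has a node at the origin. Its branch tangent to the $x$-axis is $y=Y(x)$, where $Y$ is the unique series divisible by $x^2$ that satisfies
\[
Y=-\big(c_3x^2+c_2xY+c_1Y^2+c_0Y^3/x\big)\,.
\]
By induction, the coefficient of $x^n$ in $Y$ is a homogeneous polynomial of degree $n-1$ in $\Z[c_0,\ldots,c_3]$.

\begin{de}
For a prime $p\geq5$, let $F_p(C)$ be the coefficient of $x^{p-1}$ in $Y(x)$. Let $G_p(C)$ be defined in the same way from the other branch, with $x$ and $y$ exchanged. Both are homogeneous of degree $p-2$ in the $c_j$.
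\end{de}

\begin{de}\label{leading}
The \emph{leading cubic} of \eqref{H} is a form $C$ with coefficients in $\C[\tau^{\pm1}]$, defined in the following two cases.
\begin{itemize}
\item[(i)] Suppose that $\deg P\leq d+3$, where $d\geq2$ is given. Then $C$ is the sum of the terms of $P$ of degree $3$ in $(x,y)$ and degree $d$ in $(w,\bw)$, evaluated at $(w,\bw)=(\tau,\tau^{-1})$.
\item[(ii)] Suppose that $H$ is the quartic \eqref{quartic}, so that
\[
P=\tfrac12\alpha\,xy(x+y)(w+\bw)+2^{-3/2}\beta\,(x+y)^3\,.
\]
Then $C=2^{-3/2}\beta\,x^3+\frac12\alpha\,(\tau+\tau^{-1})\,x^2y$.
\end{itemize}
\end{de}

\subsection{Resonances of prime order}

The coefficients of $H$ are arbitrary numbers, but they can still be reduced modulo almost every prime. A \emph{$p$-adic absolute value} will mean an extension $|\cdot|_p$ to $\C$ of the usual one on $\Q$. Its residue field $\Bbbk$ is algebraically closed of characteristic $p$. A number $c$ is \emph{integral} if $|c|_p\leq1$ and is a \emph{unit} if $|c|_p=1$. Given finitely many non-zero complex numbers, for every large $p$ there is a $p$-adic absolute value for which they are all units (see the Appendix).

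\begin{prop}\label{reduction}
Let $H$ and $C$ be as in Definition \ref{leading}, let $p\geq5$ be prime, and let $b$ be an integer not divisible by $p$. Suppose that, for some $p$-adic absolute value,
\begin{itemize}
\item[(a)] $\rho$ and the coefficients of $P$ are integral, and $\lambda$ is a unit;
\item[(b)] the coefficient of $\tau^b$ in $F_p(C)$ is a unit.
\end{itemize}
Then $N_{p-1}$ has a pole at $s_*=-(b+\rho p)/(\lambda p)$.
\end{prop}

\begin{proof}
Suppose not, and take $S$ from Proposition \ref{HJprop} with $a=p$. By \eqref{resonance},
\[
|\nu|_p=|\sigma^2|_p=p\,,\qquad \nu\sigma^{-2}=\lambda+\rho\sigma^{-2}\,.
\]
So $\sigma^{-1}$ reduces to zero, and $\nu\sigma^{-2}$ has the same reduction as $\lambda$.

\step{Rescaling}

In case (i) put $x=\sigma^{2-d}X$ and $S=\sigma^{4-2d}U(X,\tau)$, and divide \eqref{HJ} by $\sigma^{6-2d}$. Then $S_x=\sigma^{2-d}U_X$ and $\zeta=(1+\sigma^{2-2d}\theta U)^{1/2}$. The term $\lambda(\theta S)xS_x$ becomes $\lambda\sigma^{2-2d}(\theta U)XU_X$. A monomial of $P$ of degree $n\geq3$ in $(x,y)$ and degree $k\leq d+3-n$ in $(w,\bw)$ acquires a power of $\sigma$ with exponent
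\[
(2-d)n+k+2d-6\ \leq\ (1-d)(n-3)\ \leq\ 0\,.
\]
As $d\geq2$, the exponent is zero only when $n=3$ and $k=d$.

In case (ii) put $x=\sigma X$ and $S=\sigma U$, and divide by $\sigma^3$. Then $S_x=U_X$ and $\zeta=(1+\sigma^{-1}\theta U)^{1/2}$. The term $\lambda(\theta S)xS_x$ becomes $\lambda\sigma^{-1}(\theta U)XU_X$. A monomial containing $x^i$, and of degree $k$ in $(w,\bw)$, acquires the factor $\sigma^{i+k-3}$. The exponent is zero for $x^3$, $x^2yw$ and $x^2y\bw$, and negative for the other monomials of $P$.

The binomial series for a square root has coefficients in $\Z[1/2]$. In both cases, therefore, \eqref{HJ} becomes
\begin{equation}\label{scaled}
\sigma^{-2}\big(\theta U+\nu XU_X\big)+C(X,U_X)+E\equiv0\pmod{X^{p+1}}\,,
\end{equation}
where $E$ is a series in $X$, $U_X$, $\theta U$ and $\tau^{\pm1}$ whose coefficients have absolute value less than $1$. Each monomial of $E$ is divisible either by $(\theta U)XU_X$ or by some $X^iU_X^j$ with $i+j\geq3$.

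\step{Integrality}

Write $U=\sum_{n\geq3}U_n(\tau)X^n$. The coefficient of $X^n$ in $C(X,U_X)+E$ involves only $U_3,\ldots,U_{n-1}$. The first term of \eqref{scaled} multiplies the coefficient of $X^n\tau^l$ in $U$ by
\[
\sigma^{-2}(l+n\nu)\,.
\]
For $3\leq n<p$ this is a unit, with the same reduction as $n\lambda$. By induction, $U_3,\ldots,U_{p-1}$ have integral coefficients. For $(n,l)=(p,b)$ the multiplier is zero, so the coefficient of $X^p\tau^b$ in $C(X,U_X)+E$ vanishes.

\step{Reduction}

Now work over $\Bbbk$, and let $V$ be the reduction of $\sum_{n=3}^{p-1}nU_nX^{n-1}$. We have shown that
\[
\lambda XV+C(X,V)\equiv0\pmod{X^p}\,,
\]
and that the coefficient of $X^p\tau^b$ in $C(X,V)$ is zero. By the congruence, $V$ agrees modulo $X^{p-1}$ with the branch $Y$ attached to the cubic $C/\lambda$. Hence
\[
C(X,V)\equiv C(X,Y)=-\lambda XY\pmod{X^{p+1}}\,.
\]
The coefficient of $X^p$ on the right is $-\lambda^{3-p}F_p(C)$. By (b), its coefficient of $\tau^b$ is non-zero in $\Bbbk$. This is a contradiction.
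\end{proof}

\subsection{The quartic Hamiltonian}

\begin{thm}\label{thmA}
Let $\omega_1/\omega_2$ be irrational with $|\omega_1|<|\omega_2|$, and let $\lambda,\alpha,\beta$ be non-zero real numbers. Then the Birkhoff normal form of \eqref{quartic} diverges. More precisely, for every large prime $p$ the coefficient of $I_1^{p-1}$ has a real pole at distance $O(1/p)$ from $I_2=0$.
\end{thm}

\begin{proof}
The leading cubic has $c_0=c_1=0$, so $Y=-c_3x^2/(1+c_2x)$ and
\[
F_p(C)=-c_3c_2^{\,p-3}=-2^{-3/2}\beta\,(\alpha/2)^{p-3}(\tau+\tau^{-1})^{p-3}\,.
\]
For large $p$ choose a $p$-adic absolute value for which $\rho,\lambda,\alpha,\beta$ are units. Let $b$ be an even integer with $|b+\rho p|\leq1$. Since $0<|\rho|<1$, we have $0<|b|\leq p-3$ once $p$ is large. Up to a unit, the coefficient of $\tau^b$ in $F_p(C)$ is
\[
\binom{p-3}{(p-3+b)/2}\,,
\]
which is prime to $p$. By Proposition \ref{reduction}, $N_{p-1}$ has a pole $s_*$ with $|s_*|\leq1/(|\lambda|p)$. Divergence follows from Lemma \ref{rational}.
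\end{proof}

\section{An algebraic test in higher degree}\label{sec4}

In this section $C$ is as in case (i) of Definition \ref{leading}. The exponents of $\tau$ in each $c_j$ then lie in $[-d,d]$, and those in $F_p(C)$ and $G_p(C)$ lie in $[-dp,dp]$. We need a coefficient of $F_p(C)$ which is non-zero modulo $p$ and whose exponent is close to $-\rho p$.

It will be found by showing that $F_p(C)$ satisfies, modulo $p$, a differential equation which does not depend on $p$. This idea goes back to the work of Igusa \cite{Ig} and Manin \cite{Ma} on Hasse invariants. The case needed here is elementary and is proved in full.

\subsection{Non-degenerate cubics}

The \emph{width} of a non-zero Laurent polynomial in $\tau$ is the difference between its largest and smallest exponents. Width is additive under products. For scalar coefficients in an algebraically closed field, it counts the non-zero roots with multiplicity.

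\begin{de}
The leading cubic $C$ is \emph{non-degenerate} if its discriminant
\[
\Delta=c_1^2c_2^2-4c_0c_2^3-4c_1^3c_3-27c_0^2c_3^2+18c_0c_1c_2c_3
\]
is non-zero and has $8d$ distinct zeros in $\C^\times$.
\end{de}

\noindent As $\Delta$ has width at most $8d$, these zeros are simple. The condition says that $\tau^{4d}\Delta$ has degree $8d$, non-zero constant term and non-zero discriminant. It is therefore Zariski open.

\begin{ex}\label{example}
The real polynomial $w^d(z^3+2z\bar z^2)+\bw^d(\bar z^3+2z^2\bar z)$ has
\[
\Delta=61-32\,(\tau^{4d}+\tau^{-4d})\,.
\]
So non-degenerate leading cubics exist for every $d\geq2$.
\end{ex}

Assume from now on that $C$ is non-degenerate. Since $P$ is real, if one of $c_0,c_3$ vanished identically then so would the other, and $\Delta=c_1^2c_2^2$ would be a square. Hence $c_0c_3\neq0$.

\subsection{A differential operator}

The following construction can be made over $\C(\tau)$, and also over $\Bbbk(\tau)$ as long as $c_0c_3\Delta$ has non-zero reduction. In a splitting field write
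\[
c(u)=C(1,u)=c_0\prod_{i=1}^3(u-u_i)\,,\qquad\delta=c_0^2\prod_{i<j}(u_i-u_j)\,,
\]
so that $\delta^2=\Delta$. The derivation $\theta$ extends to this field by $\theta u_i=-(\theta c)(u_i)/c'(u_i)$. Define $r_i$ by the partial fraction expansion
\begin{equation}\label{partial}
\frac{u^2}{c(u)^2}=\sum_{i=1}^3\left(\frac{r_i}{u-u_i}+\frac{t_i}{(u-u_i)^2}\right).
\end{equation}
The left-hand side is $O(u^{-4})$ at infinity, so $r_1+r_2+r_3=0$. For $0\leq i<j\leq2$ put
\[
M_{ij}=\delta\,\big(\theta^ir_1\,\theta^jr_2-\theta^ir_2\,\theta^jr_1\big)\,.
\]
Both factors are alternating in $u_1,u_2,u_3$, so $M_{ij}$ is symmetric. It is therefore a universal integer polynomial in the coefficients of $C$, $\theta C$ and $\theta^2C$, divided by a power of $c_0\Delta$. In particular, its formation commutes with reduction.

Choose $n$ so that the operator
\[
\Lambda=(c_0\Delta)^n\big(M_{01}\theta^2-M_{02}\theta+M_{12}\big)
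\]
has no denominators. Its coefficients are then Laurent polynomials in $\tau$. Up to a factor, $\Lambda f$ is the Wronskian of $r_1,r_2,f$, so $\Lambda r_i=0$ for each $i$.

\begin{lem}\label{nonzero}
The rational function $M_{01}\in\C(\tau)$ is not zero.
\end{lem}

\begin{proof}
We first show that $c$ is irreducible over $\C(\tau)$. If not, Gauss's lemma gives $C=C_1C_2$, with $C_1$ linear and $C_2$ quadratic over $\C[\tau^{\pm1}]$. Then $\Delta$ is the discriminant of $C_2$ times the square of the resultant of $C_1$ and $C_2$. The zeros of $\Delta$ are simple, so the resultant is a monomial. But $C_2$ has width at most $2d$, so $\Delta$ has width at most $4d$, which is false. Since $\Delta$ is not a square, the Galois group of $c$ is $S_3$.

Suppose that $M_{01}=0$. Then the $\C$-span of $r_1,r_2,r_3$ has dimension at most one. It is a quotient of the irreducible two-dimensional representation $\C^3/\C(1,1,1)$ of $S_3$, and so it is zero.

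By \eqref{partial} we then have $u^2/c^2=(g/c)'$, with $g$ a polynomial in $u$ of degree at most three. As $c(0)\neq0$, we may subtract a multiple of $c$ from $g$ to make $g(0)=0$. Then $g/c$ vanishes to order three at $0$, so $g=\kappa u^3$ with $\kappa$ independent of $u$. Hence
\[
u^2=g'c-gc'=\kappa u^2\,(3c_3+2c_2u+c_1u^2)\,.
\]
Thus $c_1=c_2=0$ and $\Delta=-27c_0^2c_3^2$ is a square, a contradiction.
\end{proof}

For each large prime $p$ we now fix a $p$-adic absolute value for which the following numbers are units: $\rho$ and $\lambda$; all non-zero coefficients of $P$, $\Delta$ and $(c_0\Delta)^nM_{01}$; and the discriminant of $\tau^{4d}\Delta$. Then, over $\Bbbk$:
\begin{itemize}
\item $c_0c_3M_{01}\neq0$, and $\Delta$ has $8d$ simple zeros in $\Bbbk^\times$;
\item the order of $M_{01}$ at any point of $\Bbbk^\times$ lies in $[-L,L]$;
\item the exponents of $\tau$ in the coefficients of $\Lambda$ lie in $[-L,L]$.
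\end{itemize}
Here $L$ is a positive integer independent of $p$, because reduction introduces no new exponents.

\subsection{Residues and Wronskians in characteristic $p$}

Let $F,G\in\Bbbk[\tau^{\pm1}]$ be the reductions of $F_p(C)$ and $G_p(C)$, and write $W(f,g)=f\,\theta g-g\,\theta f$.

\begin{prop}\label{wronskian}
Over $\Bbbk$ one has $\Lambda F=\Lambda G=0$ and
\[
W(F,G)=\tfrac14\,M_{01}\,\Delta^{(p-1)/2}\,.
\]
\end{prop}

\begin{proof}
The curve $xy+C(x,y)=0$ is parametrized by the slope $u=y/x$:
\[
x=-\frac{u}{c(u)}\,,\qquad y=-\frac{u^2}{c(u)}\,.
\]
The two branches at the node are $u=0$, where $x$ is a local parameter, and $u=\infty$, where $y$ is. So
\[
F=\Res_{u=0}\frac{y\,dx}{x^p}\,,\qquad G=\Res_{u=\infty}\frac{x\,dy}{y^p}\,.
\]
In characteristic $p$ an exact form times a $p$-th power is exact, and so has no residue. We have
\[
y\,dx=\tfrac12d(xy)-\tfrac12x^2du\,,\qquad x\,dy=\tfrac12d(xy)+\tfrac12x^2du\,.
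\]
By \eqref{partial}, $x^2du$ differs by an exact form from $\sum r_i\,du/(u-u_i)$, which is regular at $0$ and at $\infty$. The polar part of $x^{-p}$ at $0$ is $-(c_3/u)^p$, and that of $y^{-p}$ at $\infty$ is $-(c_0u)^p$. Taking residues gives
\begin{equation}\label{FG}
F=-\frac12\sum_{i=1}^3r_i\left(\frac{c_3}{u_i}\right)^p,\qquad G=\frac12\sum_{i=1}^3r_i\,(c_0u_i)^p\,.
\end{equation}
Since $\theta$ annihilates $p$-th powers, $\Lambda F=\Lambda G=0$.

Substituting $r_3=-r_1-r_2$ in \eqref{FG} gives $W(F,G)=-\frac14W(r_1,r_2)\,J^p$, where
\[
J=c_0c_3\Big[(u_1^{-1}-u_3^{-1})(u_2-u_3)-(u_2^{-1}-u_3^{-1})(u_1-u_3)\Big]\,.
\]
As $u_1u_2u_3=-c_3/c_0$, this simplifies to $J=-\delta$. Hence $W(F,G)=\frac14M_{01}\delta^{p-1}$, as required.
\end{proof}

\begin{cor}\label{gap}
Let $p$ be large, and let $b_0$ be an integer with $|b_0|<dp-4d-8dL$. Then the coefficient of $\tau^b$ in $F$ is non-zero for some $b$ with $|b-b_0|\leq L$.
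\end{cor}

\begin{proof}
Suppose not. Then $F=F_-+F_+$, where the exponents of $F_-$ are less than $b_0-L$ and those of $F_+$ are greater than $b_0+L$. The exponents of $\Lambda F_-$ and $\Lambda F_+$ lie on opposite sides of $b_0$, so both vanish. Since $W(F,G)\neq0$, one of $F_\pm$, call it $f$, has $W(f,G)\neq0$. The width of $f$ is at most $dp+|b_0|$ and that of $G$ is at most $2dp$. Therefore
\begin{equation}\label{upper}
\operatorname{width}W(f,G)\leq3dp+|b_0|\,.
\end{equation}

The Wronskian of any two solutions of $\Lambda$ satisfies $M_{01}\theta W=M_{02}W$. So $W(f,G)/W(F,G)$ is annihilated by $\theta$, and is a $p$-th power in $\Bbbk(\tau)$. At every point, then, the orders of the two Wronskians are congruent modulo $p$.

At a zero of $\Delta$ the order of $W(F,G)$ differs from $(p-1)/2$ by at most $L$. For large $p$ it therefore lies between $0$ and $p-1$. The order of the Laurent polynomial $W(f,G)$ at the same point is non-negative, so it is at least $(p-1)/2-L$. Summing over the $8d$ zeros of $\Delta$ gives
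\[
\operatorname{width}W(f,G)\geq4dp-4d-8dL\,.
\]
Together with \eqref{upper}, this contradicts the bound on $|b_0|$.
\end{proof}

\subsection{The test}

\begin{thm}\label{thmB}
Let $m\geq5$, and let $H$ be of the form \eqref{class} with $\deg P\leq m$. Suppose that $\omega_1/\omega_2$ is irrational, that $|\omega_1|<(m-3)|\omega_2|$, and that the leading cubic, with $d=m-3$, is non-degenerate. Then the Birkhoff normal form of $H$ diverges. More precisely, for every large prime $p$ the coefficient of $I_1^{p-1}$ has a real pole at distance $O(1/p)$ from $I_2=0$.
\end{thm}

\begin{proof}
Since $|\rho|<d$, Corollary \ref{gap} applies to $b_0=\lfloor-\rho p\rfloor$ for all large $p$. It gives an integer $b$ with $|b+\rho p|\leq L+1$ for which the coefficient of $\tau^b$ in $F_p(C)$ is a unit. As $\rho$ is not an integer, $p$ does not divide $b$ when $p$ is large. By Proposition \ref{reduction}, $N_{p-1}$ has a pole $s_*$ with $|s_*|\leq(L+1)/(|\lambda|p)$. Divergence follows from Lemma \ref{rational}.
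\end{proof}

\begin{ex}
Let $H_0$ be any non-resonant Hamiltonian of the form \eqref{class}, integrable or not. Choose $d\geq2$ with $d+3>\deg H_0$ and $d>|\omega_1/\omega_2|$. By Example \ref{example}, the normal form of
\[
H_0+\varepsilon\operatorname{Re}\big(w^d(z^3+2z\bar z^2)\big)
\]
diverges for every real $\varepsilon\neq0$.
\end{ex}

\section{Conclusions}

A theorem of Ito \cite{It} states that an analytic Hamiltonian in $n$ degrees of freedom, with $n$ functionally independent commuting analytic integrals near a non-resonant equilibrium, has a convergent normalizing transformation. Its normal form then converges too. This gives the following.

\begin{cor}
The Hamiltonians of Theorems \ref{thmA} and \ref{thmB} have no analytic first integral functionally independent of $H$ on any neighbourhood of the origin.
\end{cor}

\noindent Ito's theorem also shows that some hypothesis on $P$ is needed in Theorem \ref{thmB}. If $P$ depends on $(w,\bw)$ only through $I_2$, then $I_2$ is an integral and the normal form converges.

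\medskip

The results carry over to any number of degrees of freedom.

\begin{prop}
Let $H$ be as in Theorem \ref{thmA} or Theorem \ref{thmB}, and let $\omega_1,\ldots,\omega_n$ be rationally independent. Let $Q$ be a real analytic germ on $\R^{2n}$ which vanishes to order three at the origin and lies in $\mathfrak a^2$, where $\mathfrak a$ is the ideal generated by $\xi_j,\eta_j$ for $j\geq3$. Then the Birkhoff normal form of $H+\sum_{j\geq3}\omega_jI_j+Q$ diverges.
\end{prop}

\begin{proof}
The formal series in $\C[[x,y,w,\bw]]+\mathfrak a^2$ form a Poisson algebra, on which reduction modulo $\mathfrak a$ is a Poisson homomorphism. In complex coordinates this algebra contains each monomial of each of its members, so the normalization can be carried out inside it. Hence the normal form, restricted to $I_3=\cdots=I_n=0$, is that of $H$.
\end{proof}

The method depends on the special form of \eqref{class} up to second order along the plane $z=0$. This makes the periodic orbits in the plane and their Floquet exponents explicit, and it is why the $N_j$ are rational. In degree $m$ it amounts to $O(m^2)$ linear conditions on about $m^4/24$ coefficients. Nothing is proved here without these conditions. In particular, systems of the form kinetic plus potential energy are not covered. For them the resonant actions are in general given by transcendental equations, and we do not know what should replace reduction modulo $p$.

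\medskip

Within the family \eqref{class}, Theorem \ref{thmB} confines the convergent normal forms to an explicit algebraic hypersurface, for $m\geq5$ and frequencies in the stated range. It would be interesting to know whether they form an algebraic set, and whether all of them come from a second polynomial integral.

\section*{Appendix}

The following standard fact supplies the absolute values used in Sections \ref{sec3} and \ref{sec4}.

\begin{lemA}
Let $\Sigma$ be a finite subset of $\C^\times$. For all but finitely many primes $p$, the $p$-adic absolute value of $\Q$ has an extension to $\C$ for which every element of $\Sigma$ is a unit.
\end{lemA}

\begin{proof}
Apply Noether normalization to the $\Q$-algebra generated by the elements of $\Sigma$ and their inverses, and clear denominators. This gives algebraically independent $t_1,\ldots,t_r\in\C$ and a positive integer $n$ such that each generator is integral over $\Z[1/n][t_1,\ldots,t_r]$.

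Let $p$ be a prime not dividing $n$. Complete $t_1,\ldots,t_r$ to a transcendence basis of $\C$ over $\Q$. Give the field generated by this basis the Gauss norm, for which the absolute value of a polynomial is the largest $p$-adic absolute value of its coefficients. Then extend this absolute value to the algebraic extension $\C$. All elements of $\Z[1/n][t_1,\ldots,t_r]$ have absolute value at most one, and so does every number integral over this ring. Hence $|c|_p\leq1$ and $|c^{-1}|_p\leq1$ for each $c\in\Sigma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Fa} B. Fayad, \emph{Lyapunov unstable elliptic equilibria}, J. Amer. Math. Soc. \textbf{36} (2023), 81--106.

\bibitem{GS} M. Garay and D. van Straten, \emph{The Hamiltonian normal form}, arXiv:2605.20909.

\bibitem{Go} X. Gong, \emph{Existence of divergent Birkhoff normal forms of Hamiltonian functions}, Illinois J. Math. \textbf{56} (2012), 85--94.

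\bibitem{Ig} J. Igusa, \emph{Class number of a definite quaternion with prime discriminant}, Proc. Nat. Acad. Sci. U.S.A. \textbf{44} (1958), 312--314.

\bibitem{It} H. Ito, \emph{Convergence of Birkhoff normal forms for integrable systems}, Comment. Math. Helv. \textbf{64} (1989), 412--461.

\bibitem{Kr} R. Krikorian, \emph{On the divergence of Birkhoff normal forms}, Publ. Math. IH\'ES \textbf{135} (2022), 1--181.

\bibitem{Ma} Yu. I. Manin, \emph{The Hasse--Witt matrix of an algebraic curve}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{25} (1961), 153--172.

\bibitem{Mo} J. Moser, \emph{On the integrability of area preserving Cremona mappings near an elliptic fixed point}, Bol. Soc. Mat. Mexicana (2) \textbf{5} (1960), 176--180.

\bibitem{PM} R. P\'erez-Marco, \emph{Convergence or generic divergence of the Birkhoff normal form}, Ann. of Math. (2) \textbf{157} (2003), 557--574; arXiv:math/0009028.

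\bibitem{Si} C. L. Siegel, \emph{\"Uber die Existenz einer Normalform analytischer Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung}, Math. Ann. \textbf{128} (1954), 144--170.

\bibitem{SM} C. L. Siegel and J. K. Moser, \emph{Lectures on Celestial Mechanics}, Springer, 1971.

\end{thebibliography}

\end{document}
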